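\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,bm,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbbm 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
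\newcommand{\cF}{\mathcal F}
\newcommand{\gA}{\mathfrak A}
\newcommand{\sH}{\mathsf H}
\newcommand{\sW}{\mathsf W}
\newcommand{\sU}{\mathsf U}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bL}{\bm\Lambda}
\newcommand{\bp}{\mathbf p}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\QED}{\mathrm{QED}}

\title[Mittleman's principle from no-photon QED]{A rigorous derivation of Mittleman's principle and of the fine structure from many-body no-photon QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum electrodynamics, no-pair Hamiltonian, Mittleman's principle, Dirac--Fock model, vacuum polarization, renormalization.}
\subjclass[2020]{81V10, 81V55, 35Q40}

\begin{document}

\begin{abstract}
We derive the relativistic many-electron Hamiltonian of atomic physics from no-photon QED, with no mean-field approximation and with the vacuum polarization included. The electron-positron field is regularized on a lattice whose spacing is any fixed fraction of the Compton wavelength, in a periodic box whose side may be an arbitrarily large power of the velocity of light $c$. After a renormalization of the mass and of the charge, which is the same for all atoms and molecules, each bound state energy agrees with Mittleman's max-min level up to $\mathcal O(c^{-3}(\log c)^5)$. This covers all the relativistic effects of order $c^{-2}$ of the model. As consequences, we obtain Sommerfeld's fine structure formula, and we show that for weak repulsion the Dirac--Fock ground state energy differs from the QED one only by the correlation energy, to the same accuracy. The proof rests on a normal form for the Dirac sea with unscreened Coulomb interaction.
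\end{abstract}

\maketitle

\section{Introduction}

Relativistic computations for atoms and molecules start from the Dirac--Coulomb Hamiltonian or from its mean-field version, the Dirac--Fock (DF) model. Neither is bounded from below, and both are used as substitutes for Quantum Electrodynamics (QED). Brown and Ravenhall \cite{BR} and Sucher \cite{Sucher} restored a lower bound by freezing a Dirac sea and keeping the electrons orthogonal to it. The resulting \emph{no-pair} energies depend on the sea, and Mittleman \cite{Mittleman} argued that the physical ones are found by optimizing over it. This paper proves that his prescription gives the energy levels of no-photon QED when the velocity of light $c$ is large, with an error much smaller than the relativistic effects, which are of order $c^{-2}$.

Mathematical work on Mittleman's principle has taken the max-min energy as the \emph{definition} of the physical energy. In the Hartree--Fock approximation \cite{BBHS,BFHS} this energy is denoted by $e_q$, where $q$ is the number of electrons. Barbaroux, Esteban and S\'er\'e \cite{BES}, who state the derivation of the DF model from QED as an open problem, showed that $e_q$ equals the DF ground state energy $E_q$ for closed shells and weak repulsion $\alpha$. Meng \cite{Meng} used S\'er\'e's definition of $E_q$ \cite{Sere} to prove $e_q\le E_q\le e_q+C\alpha^2c^{-4}$ for all shells. Meng and Siedentop \cite{MS} compared the many-body max-min energy of heavy atoms with the energy in the Furry picture. In all these works the sea does not react to the charges. That its reaction should cost only $\mathcal O(c^{-3})$ is taken from the physics literature in \cite[Remark 2.8]{Meng}.

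The reaction of the sea has been studied in the Bogoliubov--Dirac--Fock model of Chaix and Iracane \cite{CI}. Hainzl, Lewin and Solovej \cite{HLSo} defined the no-photon QED Hamiltonian in a periodic box with an ultraviolet cut-off, and obtained this model by restricting the Hamiltonian to Hartree--Fock states. Hainzl, Lewin and S\'er\'e \cite{HLS} proved that its electrons converge to a non-relativistic Hartree--Fock ground state as $c\to\infty$. Charge renormalization was carried out for the reduced model in \cite{GLS}. These are mean-field results, and the limit in \cite{HLS} is at leading order. Beyond the mean field, ground states have been constructed for small coupling and square integrable interaction kernels \cite{BDG}. We know of no earlier derivation of atomic energy levels, even at leading order in $c$, from the many-body electron-positron field with a translation-invariant Coulomb interaction and a cut-off above the scale of pair creation.

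Our main result (Theorem \ref{th:main}) concerns the exact eigenvalues of such a Hamiltonian. There are a bare mass and a bare charge, independent of the nuclei and of $q$, for which the $j$-th binding energy $E_j^{\QED}$ and the $j$-th many-body Mittleman level $\lambda_j^{\rm M}$ satisfy
\[
 \big|E_j^{\QED}-\lambda_j^{\rm M}\big|\le C\,\frac{(\log c)^5}{c^3}.
\]
Point nuclei, neutral atoms, open shells and excited states are allowed, and $\alpha$ need not be small. Sommerfeld's formula (Corollary \ref{cor:hydrogen}) and a comparison of the DF model with QED (Corollary \ref{cor:DF}) follow. The models and the results are stated in Section \ref{sec:model}.

In Section \ref{sec:nopair} we show that Mittleman's levels agree up to $\mathcal O(c^{-3})$ with the levels of the free picture in a large box. This reduces the main result, in Section \ref{sec:reduction}, to a comparison of two operators in the same box (Theorem \ref{th:box}).

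That comparison is not a regular perturbation problem. The interaction energy of the sea is proportional to the volume, and the Coulomb potential is not summable, so the stability theory of gapped fermions with short-range forces \cite{DRS} does not apply. We use charge conservation instead. Apart from the Coulomb energy of the real charges, every term of the perturbation series involves the Coulomb potential only through the electric field, which is square summable, or through the dipole kernel $|x|^{-3}$, which is summable up to a logarithm. In Section \ref{sec:normal} we show that such terms form a Lie algebra, and we construct two unitary transformations from it. The first one dresses the vacuum to an order high enough to beat the volume. The second one separates the slow electrons from the pairs. In Section \ref{sec:error} we prove that, to our accuracy, all terms of order two and higher amount to a change of the rest energy, of the mass and of the charge. Some standard estimates are collected in the Appendix.

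Several ideas come from elsewhere. Dressing transformations go back to Greenberg and Schweber \cite{GS}. Normal forms for extensive systems are developed in \cite{DFFR,BDL}, and we invert the commutator with the free Hamiltonian by a filtered time integral as in \cite{HW,BDF}. Kohn \cite{Kohn} showed by formal perturbation theory that a slow charge in an insulator is described by an effective mass and a dielectric constant. Our power counting is that of effective field theory \cite{CL}.

\section{Models, Mittleman's principle and main results}\label{sec:model}

We use the units of \cite{Meng}. The free Dirac operator on $L^2(\R^3;\CC^4)$ is $\D=c\,\bm\alpha\cdot p+c^2\beta$, where $p=-i\nabla$ and $\bm\alpha,\beta$ are the Dirac matrices in the standard representation. We set $\Lambda^\pm=\one_{(0,\infty)}(\pm\D)$. The nuclei are described by a nonnegative measure $\mu$ with compact support and total mass $Z>0$, and $V=\mu*|x|^{-1}$. The strength of the repulsion is $\alpha\in[0,\alpha_0]$, where $\alpha_0$ is fixed. In Hartree units $\alpha=1$ and $c\approx137$. The $j$-th min-max value of a self-adjoint operator $A$ bounded from below is written $\sigma_j(A)$.

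\subsection{The no-pair model and Mittleman's levels}
The Dirac--Coulomb expression for $q$ electrons is
\[
 H=\sum_{i=1}^q(\D_i-c^2)+\cU,\qquad \cU=-\sum_{i=1}^qV(x_i)+\sum_{i<l}\frac{\alpha}{|x_i-x_l|}.
\]
For a one-particle projector $P$, let $\bP=P^{\otimes q}$ and
\[
 \lambda_j(P):=\sigma_j\big(\bP H\bP\ \text{on}\ \textstyle\bigwedge^q\Ran P\big).
\]
Let $\Gamma_q$ be the set of operators $0\le g\le1$ such that $\Tr g\le q$ and $(1-\Delta)^{1/4}g(1-\Delta)^{1/4}$ is trace class. For $g\in\Gamma_q$ with density $\rho_g$, put
\[
 W_g=\rho_g*\frac1{|x|}-\frac{g(x,y)}{|x-y|},\qquad \D_g=\D-V+\alpha W_g,\qquad P_g^+=\one_{(0,\infty)}(\D_g).
\]
The choices $P=\Lambda^+$ and $P=P_0^+$ are the free picture and the Furry picture. Mittleman's levels are
\[
 \lambda_j^{\rm M}:=\sup_{g\in\Gamma_q}\lambda_j(P_g^+).
\]
The non-relativistic counterpart of $H$ is $H^{\rm S}_\alpha=-\frac12\sum_i\Delta_i+\cU$ on $\bigwedge^qL^2(\R^3;\CC^2)$.

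\subsection{The Dirac--Fock ground state energy}
Following \cite{Sere}, $E_q$ is the minimum of $\Tr[(\D-V-c^2)\gamma]+\frac\alpha2\Tr[W_\gamma\gamma]$ over all $\gamma\in\Gamma_q$ with $P_\gamma^+\gamma P^+_\gamma=\gamma$. Let $e_q^{(g)}$ be the infimum of $\langle\Phi,H\Phi\rangle$ over normalized Slater determinants with orbitals in $P_g^+H^{1/2}$. The next theorem is used only for Corollary \ref{cor:DF}.

\begin{theorem}[\cite{BFHS}; {\cite[Theorems 2.5 and 2.11, Proposition 4.1]{Meng}}]\label{th:known}
Fix $\mu$ and $q$. Let $\alpha>0$ be small and $c$ large. For $g\in\Gamma_q$, the infimum $e_q^{(g)}$ is attained. The orbitals of a minimizer, with density matrix $\gamma$, can be taken to be eigenfunctions of $P_g^+\D_\gamma P_g^+$ with eigenvalues in $(0,c^2)$. Moreover $e_q^{(g)}\le E_q\le e_q^{(\gamma_*)}+C\alpha^2c^{-4}$, where $\gamma_*\in\Gamma_q$ is a DF ground state.
\end{theorem}

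\subsection{No-photon QED}
We take the Coulomb gauge Hamiltonian of \cite{HLSo}, with a lattice in place of the sharp momentum cut-off. The lattice keeps the local conservation of charge.

Fix $a\in(0,1]$, as small as one wishes, and a smooth radial function $0\le\chi\le1$ with $\chi(p)=1$ for $|p|\le1/a$ and $\chi(p)=0$ for $|p|\ge3/a$. On $[-\pi/a,\pi/a]^3$ define
\begin{equation}\label{eq:d}
 \mathfrak d(p)=\chi(p)\,\bm\alpha\cdot p+\mathfrak m(p)\beta,\qquad \mathfrak m=1+\frac{1-\chi}a,\qquad \omega=\sqrt{\chi^2p^2+\mathfrak m^2}.
\end{equation}
These functions are smooth and periodic, $\mathfrak d^2=\omega^2$, and $\omega(p)>1$ for $p\neq0$. Below the cut-off $1/a$, $\mathfrak d$ is the Dirac symbol.

Let $m_0>0$ be the bare mass, $\kappa>0$ the square of the bare unit of charge, and $N$ an odd integer. The box is $\mathbb T_L=\R^3/L\ZZ^3$ with $L=Na/(m_0c)$. It carries a cubic lattice with $N^3$ sites and spacing $a/(m_0c)$. On the fermionic Fock space with fields $\psi_{x,\sigma}$, where $x$ is a site and $1\le\sigma\le4$, the charge density is
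\[
 \rho(x)=\frac12\sum_\sigma[\psi^*_{x,\sigma},\psi_{x,\sigma}]=\sum_\sigma\psi^*_{x,\sigma}\psi_{x,\sigma}-2 .
\]
Let $G_L(x)=4\pi L^{-3}\sum_{k\in(2\pi/L)\ZZ^3\setminus\{0\}}|k|^{-2}e^{ik\cdot x}$ be the periodic Coulomb potential, and let $G_L^\chi$ be the same sum with the additional factor $\chi(k/m_0c)$. The Hamiltonian is
\begin{equation}\label{eq:HQED}
 \mathbb H=m_0c^2\,\mathrm d\Gamma\Big(\mathfrak d\Big(\frac p{m_0c}\Big)\Big)-\kappa\sum_x(G_L^\chi*\mu)(x)\rho(x)+\frac{\kappa\alpha}2\sum_{x,y}G_L^\chi(x-y)\rho(x)\rho(y).
\end{equation}
No Dirac sea is chosen in \eqref{eq:HQED}, and all pair creation terms are present. The charge $Q=\sum_x\rho(x)$ is conserved. Let $\mathbb E_j(q,\mu)$ be the $j$-th eigenvalue of $\mathbb H$ in the sector $Q=q$, counted with multiplicity. We subtract the energy of the polarized vacuum and the rest energies of $q$ free electrons:
\begin{equation}\label{eq:EQED}
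 E_j^{\QED}:=\mathbb E_j(q,\mu)-\mathbb E_1(0,\mu)-q\big(\mathbb E_1(1,0)-\mathbb E_1(0,0)\big).
\end{equation}

\subsection{Main results}
We consider bound states.

\begin{assumption}\label{ass}
For all $\alpha\in[0,\alpha_0]$, the operator $H^{\rm S}_\alpha$ has at least $j$ eigenvalues below its essential spectrum.
\end{assumption}

By Zhislin's theorem \cite{Zhislin}, this holds for every $j$ if $\alpha_0(q-1)<Z$, in particular for neutral atoms and molecules.

\begin{theorem}[Mittleman's principle in no-photon QED]\label{th:main}
Fix $a$, $\chi$, $\alpha_0$ and $K>5$. For $c$ large, $\alpha\in[0,\alpha_0]$ and odd $N\in[c,c^K]$, there are bare parameters
\[
 m_0=1+\mathcal O(c^{-1}),\qquad \kappa=1+\mathcal O(c^{-1}),
\]
independent of $\mu$, $q$ and $j$, with the following property. For all $\mu$, $q$, $j$ satisfying Assumption \ref{ass} there are constants $C$ and $c_0$ such that
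\begin{equation}\label{eq:main}
 \big|E_j^{\QED}-\lambda_j^{\rm M}\big|\le C\,\frac{(\log c)^5}{c^3}
\end{equation}
whenever $c\ge c_0$, $\alpha\in[0,\alpha_0]$ and $c^5\le N\le c^K$. The same bound holds with $\lambda_j(\Lambda^+)$ or $\lambda_j(P_0^+)$ in place of $\lambda_j^{\rm M}$.
\end{theorem}

In both corollaries the parameters are those of Theorem \ref{th:main}.

\begin{corollary}[Fine structure of hydrogen]\label{cor:hydrogen}
Let $q=1$ and $\mu=Z\delta_0$. If the $j$-th Dirac--Coulomb eigenvalue has principal quantum number $n$ and total angular momentum $J$, then
\[
 E_j^{\QED}=-\frac{Z^2}{2n^2}-\frac{Z^4}{2n^4c^2}\Big(\frac n{J+1/2}-\frac34\Big)+\mathcal O\Big(\frac{(\log c)^5}{c^3}\Big).
\]
\end{corollary}

\begin{corollary}[The DF model and QED]\label{cor:DF}
Fix $\mu$ and $q$, and let $E_{\rm corr}:=e_q^{(0)}-\lambda_1(P_0^+)\ge0$ be the correlation energy in the Furry picture. For $\alpha>0$ small and $c$ large,
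\[
 E_q=E_1^{\QED}+E_{\rm corr}+\mathcal O\big(c^{-3}(\log c)^5\big).
\]
If the shells are closed, that is $\sigma_q(-\frac12\Delta-V)<\sigma_{q+1}(-\frac12\Delta-V)$ on $L^2(\R^3;\CC^2)$, then $E_{\rm corr}\le C\alpha^2$.
\end{corollary}

\begin{remark}
By Lemma \ref{lem:charge} and \eqref{eq:ren}, $\kappa-1$ is exactly of order $\alpha/c$. Thus, for fixed $\alpha>0$, the vacuum polarization is larger than the relativistic effects, and it becomes smaller only after renormalization. The power $c^{-3}$ is that of the Lamb shift, so we expect it to be optimal. We do not prove this.
\end{remark}

\begin{remark}
The theorem has three limitations. As in \cite{BFHS,HLSo,HLS,Meng} there are no transverse photons, hence no Breit interaction. The ultraviolet cut-off $m_0c/a$ is any multiple of $m_0c$, but $C$ and $c_0$ depend on $a$. Finally, $K$ is arbitrary, but we do not take the limit $L\to\infty$ at fixed $c$.
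\end{remark}

\section{Properties of the no-pair model}\label{sec:nopair}

In this section $c$ is large, and the constants do not depend on $c$, $L$, $g$ or $\alpha\in[0,\alpha_0]$. Let $T(p)=\sqrt{c^4+c^2p^2}-c^2$, $\mathbf T=\sum_iT(p_i)$, $|\bp|^2=\sum_ip_i^2$, $\bL=(\Lambda^+)^{\otimes q}$ and
\[
 \|\Psi\|_*:=\|\Psi\|+\sum_i\|(\D_i-c^2)\Psi\|.
\]
Since $|\D-c^2|\ge T$ and $p^2=2T+T^2/c^2$, Hardy's inequality gives
\begin{equation}\label{eq:star}
 \min(|\bp|^2,c|\bp|)\le C\mathbf T,\qquad \|\mathbf T\Psi\|+\|\Psi\|_{H^1}+\|H\Psi\|\le C\|\Psi\|_* .
\end{equation}
We call $P=\one_{(0,\infty)}(\D+A)$ \emph{admissible} if $A=0$ or $A=-V+\alpha W_g$ with $g\in\Gamma_q$. Then $\|Af\|\le C\|f\|_{H^1}$ by Hardy's inequality (see \cite[Lemma A.1]{Meng}), and Lemma \ref{lem:basic} applies.

\subsection{Change of the Dirac sea}

\begin{lemma}\label{lem:sea}
Let $P\in\{\Lambda^+,P_0^+\}$, let $P'$ be admissible and let $\Psi\in\bP H^1$. Then
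\[
 \|(1-\bP')\Psi\|\le Cc^{-2}\|\Psi\|_*,\qquad \langle\bP'\Psi,H\bP'\Psi\rangle\le\langle\Psi,H\Psi\rangle+Cc^{-3}\|\Psi\|_*^2 .
\]
\end{lemma}

\begin{proof}
Let $\|\Psi\|_*=1$ and $\eta=(1-\bP')\Psi$. Lemma \ref{lem:basic}(iii) gives $\|\eta\|\le Cc^{-2}$ and $\|(1-\bP')\bP\|\le C/c$. The difference of the two energies is
\begin{equation}\label{eq:diff}
 \langle\eta,H\eta\rangle-2\operatorname{Re}\langle\eta,H\Psi\rangle\le\langle\eta,H\eta\rangle+2\|\eta\|\,\|(1-\bP)H\Psi\|+Cc^{-3}.
\end{equation}

\textbf{Estimate on $\langle\eta,H\eta\rangle$.} Let $\D'$ be the operator defining $P'$, and $\mathcal T_i=|\D_i'-c^2|$. By Lemma \ref{lem:basic}(i) and the monotonicity of the square root, $H-\sum_i(\D_i'-c^2)\le\frac12\sum_i\mathcal T_i+C$. On $\Ran(1-P_i')$ we have $\D_i'-c^2=-\mathcal T_i\le-c^2$. As $\sum_i(1-P_i')\ge1-\bP'$,
\[
 \langle\eta,H\eta\rangle\le\frac32\sum_i\langle\eta,P_i'\mathcal T_i\eta\rangle-\Big(\frac{c^2}2-C\Big)\|\eta\|^2 .
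\]
Put $Q_i=1-\prod_{l\ne i}P_l'$. Then $P_i'\eta=P_i'Q_i\Psi$, and $\mathcal T_i\Psi\in\Ran P_l$ for $l\neq i$. Hence
$\langle\eta,P_i'\mathcal T_i\eta\rangle\le\|Q_i\Psi\|\,\|Q_i\mathcal T_i\Psi\|\le Cc^{-2}c^{-1}$. Thus $\langle\eta,H\eta\rangle\le Cc^{-3}-\frac14c^2\|\eta\|^2$.

\textbf{Estimate on $(1-\bP)H\Psi$.} By \eqref{eq:diff} and the last bound, it suffices to prove $\|(1-\bP)H\Psi\|\le Cc^{-1/2}$. Up to terms commuting with $\bP$, $H$ is a superposition, with bounded total weight, of potentials $\phi=|x_l-y|^{-1}$, where $y$ is a fixed point or another electron. So we must bound $(1-P_i)\phi\Psi$, or equivalently, up to $C/c$, $\Lambda_i^-\phi\Psi$.

Let $\beta^-=(1-\beta)/2$ and $\vartheta=\min(|\bp|/c,1)$. The symbol of $\Lambda_i^--\beta_i^-$ is bounded by $C\vartheta$. By Hardy's inequality,
\[
 \|\Lambda_i^-\phi\Psi\|\le\|\phi\beta_i^-\Psi\|+C\|\vartheta\phi\Psi\|\le C\big(\||\bp|\Lambda_i^-\Psi\|+\||\bp|\vartheta\Psi\|+\|\vartheta\phi\Psi\|\big).
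\]
The first two terms are $\mathcal O(1/c)$, because $|\bp|\le c+C\mathbf T/c$, $\|\Lambda_i^-\Psi\|\le Cc^{-2}$ and $|\bp|\vartheta\le C\mathbf T/c$. For the third, let $\Psi_<=\one(|\bp|\le c)\Psi$. By \eqref{eq:star}, $\|\Psi-\Psi_<\|_{H^1}\le C/c$ and $\|\Psi_<\|_{H^2}\le C$. Let $\phi_1=\min(\phi,c)$. In $L^2(\R^3)$ the functions $\phi-\phi_1$ and $c^{-1}\nabla\phi_1$ have norm $\mathcal O(c^{-1/2})$. The embedding $H^2(\R^3)\subset L^\infty$ and Hardy's inequality now give
\[
 \|\vartheta\phi\Psi\|\le C/c+\|(\phi-\phi_1)\Psi_<\|+c^{-1}\|\nabla(\phi_1\Psi_<)\|\le Cc^{-1/2}.\qedhere
\]
\end{proof}

Let $u(p):\CC^2\to\CC^4$ be the usual isometry onto the positive subspace of $\bm\alpha\cdot p+\beta$,
\begin{equation}\label{eq:u}
 u(p)=\frac1{\sqrt{2\langle p\rangle(\langle p\rangle+1)}}\begin{pmatrix}\langle p\rangle+1\\ \bm\sigma\cdot p\end{pmatrix},\qquad \langle p\rangle=\sqrt{1+p^2}.
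\end{equation}

\begin{lemma}\label{lem:NR}
Let $c\to\infty$ and $\alpha\to\alpha_\infty$, under Assumption \ref{ass}. Then $\lambda_i(\Lambda^+)\to\sigma_i(H^{\rm S}_{\alpha_\infty})$ for $i\le j$. If $E\notin\sigma(H^{\rm S}_{\alpha_\infty})$ lies below the essential spectrum, the spectral projector of $\bL H\bL$ for $(-\infty,E]$ converges in norm to a projector of finite rank.
\end{lemma}

\begin{proof}
Let $\bu=\bigotimes_iu(p_i/c)$ and $\bu_0=u(0)^{\otimes q}$. Then $\bL H\bL$ is unitarily equivalent to $\mathbf T+\bu^*\cU\bu$. We have $0\le\frac12|\bp|^2-\mathbf T\le c^{-2}\mathbf T|\bp|^2$ and $|\bu-\bu_0|\le C|\bp|/c$. Hence
\[
 \big\|(1+\mathbf T)^{-1}\big(\mathbf T+\bu^*\cU\bu-H^{\rm S}_{\alpha_\infty}\big)(1+|\bp|^2)^{-1}\big\|\le C(c^{-1}+|\alpha-\alpha_\infty|).
\]
By Lemma \ref{lem:basic}(iv), this implies norm resolvent convergence. Since $\bu\to\bu_0$ strongly, the lemma follows.
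\end{proof}

\begin{proposition}\label{prop:pictures}
Under Assumption \ref{ass}, $\lambda_j(\Lambda^+)$, $\lambda_j(P_0^+)$ and $\lambda_j^{\rm M}$ are bounded and differ by $\mathcal O(c^{-3})$.
\end{proposition}

\begin{proof}
Let $P\in\{\Lambda^+,P_0^+\}$ satisfy $\lambda_j(P)\le C$. The spectral subspace of $\bP H\bP$ below $\lambda_j(P)+c^{-3}$ has dimension at least $j$, and on it $\|\Psi\|_*\le C\|\Psi\|$ by Lemma \ref{lem:basic}(iv). Lemma \ref{lem:sea} and the min-max principle give $\lambda_j(P')\le\lambda_j(P)+Cc^{-3}$ for all admissible $P'$. By Lemma \ref{lem:NR} we may take $P=\Lambda^+$, and we obtain $\lambda_j(P_0^+)\le\lambda_j^{\rm M}\le\lambda_j(\Lambda^+)+Cc^{-3}$. We then take $P=P_0^+$ and $P'=\Lambda^+$.
\end{proof}

\subsection{The no-pair model in a box}
Let $H_L$ and $\bL_L$ be defined as $H$ and $\bL$, but on $\mathbb T_L$ and with $G_L$ in place of $|x|^{-1}$. Let $\lambda_j^L$ be the $j$-th eigenvalue of $\bL_LH_L\bL_L$ on the antisymmetric functions in $\Ran\bL_L$.

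\begin{proposition}\label{prop:box}
Under Assumption \ref{ass}, $|\lambda_j^L-\lambda_j(\Lambda^+)|\le Cc/L$ for $L\ge c^2$.
\end{proposition}

\begin{proof}
It is enough to prove the bound along sequences with $c\to\infty$ and $\alpha\to\alpha_\infty$. We use $G_L(x)=\operatorname{dist}(x,L\ZZ^3)^{-1}+\mathcal O(1/L)$. We also use that, by \eqref{eq:star}, the energy is Lipschitz for the $L^2$ norm on sets bounded for $\|\cdot\|_*$.

Take a real $\vartheta\in C_c^\infty(\R^3)$ with $\sum_{n\in\ZZ^3}\vartheta(x+n)^2=1$ and $\vartheta(x)=1$ for $|x|\le1/4$. Multiplication of periodic functions by $\prod_i\vartheta(x_i/L)$ is an isometry $\mathcal J$ from $L^2(\mathbb T_L^q)$ to $L^2(\R^{3q})$ which preserves antisymmetry. We have $\mathcal J^*\D_i\mathcal J=\D_i$ and $\|\D_i\mathcal J-\mathcal J\D_i\|\le Cc/L$. Moreover $\mathcal J^*V(x_i)\mathcal J=(G_L*\mu)(x_i)+\mathcal O(1/L)$, and $\mathcal J^*|x_i-x_l|^{-1}\mathcal J\le\operatorname{dist}(x_i-x_l,L\ZZ^3)^{-1}$. With Lemma \ref{lem:basic}(v), we get
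\begin{equation}\label{eq:J}
 \mathcal J^*H\mathcal J\le H_L+C/L,\qquad\|\bL\mathcal J-\mathcal J\bL_L\|\le C/L .
\end{equation}

\textbf{Step 1. Localization.} Let $\zeta$ be a smooth radial function on $\R^{3q}$, equal to $0$ in the ball of radius $L/8$ and to $1$ outside the ball of radius $L/4$, with $|\nabla\zeta|\le C/L$. By Lemma \ref{lem:basic}(v), $[\bL,\zeta]=\mathcal O(1/L)$ on $L^2$ and on $H^1$. Choose $E>\sigma_j(H^{\rm S}_{\alpha_\infty})$ as in Lemma \ref{lem:NR}, and let $\Pi_E$ be the spectral projector considered there. If $\Psi$ is one of the first $j$ normalized eigenfunctions of $\bL H\bL$, with eigenvalue $\lambda$, then
\[
 (\bL H\bL-\lambda)\bL\zeta\Psi=\bL\Big(\sum_i[\D_i,\zeta]+[\bL,\zeta]\,\cU+\cU\,[\bL,\zeta]\Big)\Psi=\mathcal O(c/L).
\]
Thus $\|(1-\Pi_E)\zeta\Psi\|\le Cc/L$. By Lemma \ref{lem:NR}, $\|\Pi_E\one_{\operatorname{supp}\zeta}\|\to0$. Hence $\|\zeta\Psi\|\le Cc/L$.

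\textbf{Step 2. Trial spaces.} Let $\Psi$ be normalized in the span of these eigenfunctions, and let $\Phi=(1-\zeta)\Psi$. Because of its support, $\Phi=\mathcal J\Phi_L$ with $\Phi_L=\mathcal J^*\Phi$, and $\langle\Phi_L,H_L\Phi_L\rangle=\langle\Phi,H\Phi\rangle+\mathcal O(1/L)$. By Step 1 and \eqref{eq:J}, $\|(1-\bL_L)\Phi_L\|\le Cc/L$. The trial functions $\bL_L\Phi_L$ therefore give $\lambda_j^L\le\lambda_j(\Lambda^+)+Cc/L$.

In particular $\lambda_j^L\le C$, so the first $j$ eigenfunctions in the box are bounded for $\|\cdot\|_*$. Applying $\bL\mathcal J$ to them and using \eqref{eq:J} gives the opposite inequality.
\end{proof}

\section{The no-pair model is an approximation of QED}\label{sec:reduction}

The main step is the following theorem, which is proved in Sections \ref{sec:normal} and \ref{sec:error}. It needs no binding assumption.

\begin{theorem}[Error bound in the box]\label{th:box}
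Fix $a$, $\chi$, $\alpha_0$ and $K$. For $c$ large, $\alpha\in[0,\alpha_0]$ and odd $N\in[c,c^K]$, there are $m_0,\kappa=1+\mathcal O(1/c)$, independent of $\mu$ and $q$, with the following property. For all $q$, $Z$ and $E$ there are $C$ and $c_0$ such that, for $c\ge c_0$,
\[
 \big|E_j^{\QED}-\lambda_j^L\big|\le Cc^{-3}(\log c)^5
\]
for every $\mu$ of mass at most $Z$ and every $j$ with $\lambda_j^L\le E$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $N\ge c^5$, then $L\ge ac^4/2$. By Propositions \ref{prop:pictures} and \ref{prop:box}, $\lambda_j^L$ is bounded and within $\mathcal O(c^{-3})$ of $\lambda_j(\Lambda^+)$, $\lambda_j(P_0^+)$ and $\lambda_j^{\rm M}$. Now apply Theorem \ref{th:box}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hydrogen}]
For $q=1$, $c^2+\lambda_j(P_0^+)$ is the $j$-th eigenvalue of $\D-Z/|x|$. It remains to expand the explicit formula for these eigenvalues in powers of $c^{-2}$.
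\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DF}]
Assumption \ref{ass} holds with $j=2$ for $\alpha_0$ small. Let $\Phi$ be a minimizer for $e_q^{(0)}$ as in Theorem \ref{th:known}. Its orbitals solve $(\D-V-\lambda)f=-\alpha P_0^+W_\gamma f$ with $\lambda<c^2$. Since $W_\gamma\ge0$, Lemma \ref{lem:basic}(ii) gives $\lambda\ge c^2-C$, and then Lemma \ref{lem:basic}(i) gives $\|\Phi\|_*\le C$. The vector $(P^+_{\gamma_*})^{\otimes q}\Phi$ is a multiple of a Slater determinant. So Lemma \ref{lem:sea} yields $e_q^{(\gamma_*)}\le e_q^{(0)}+Cc^{-3}$. By Theorem \ref{th:known}, $E_q=e_q^{(0)}+\mathcal O(c^{-3})$, and the first claim follows from Theorem \ref{th:main}.

For closed shells, Lemma \ref{lem:NR} and Proposition \ref{prop:pictures} show that the Furry Hamiltonian with $\alpha=0$ has a simple ground state $\Phi_0$, with a gap bounded below uniformly in $c$. This state is a Slater determinant and $\|\Phi_0\|_*\le C$. For $\alpha>0$ its energy increases by $\mathcal O(\alpha)$ and its variance is $\mathcal O(\alpha^2)$, while the second min-max value does not decrease. Temple's inequality gives $e_q^{(0)}\le\langle\Phi_0,H\Phi_0\rangle\le\lambda_1(P_0^+)+C\alpha^2$.
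\end{proof}

\section{Normal form of the QED Hamiltonian}\label{sec:normal}

\subsection{Change of units and of basis}
We measure lengths in units of $1/(m_0c)$ and energies in units of $m_0c^2$. The lattice becomes $(a\ZZ/\ell\ZZ)^3$ with $\ell=Na$, and $\mu$ becomes a measure $\mu'$ of the same mass. Put
\[
 \eps:=\kappa/c,\qquad\tau:=\log N .
\]
From now on $\eps$ is small and $(2\eps)^{-1}\le N\le(2/\eps)^K$. Constants depend only on $a,\chi,\alpha_0,K,q,Z$, and later on $E$. The parameters $m_0$ and $\kappa$ are chosen at the end of Section \ref{sec:error}.

For lattice functions, $(f,f')=\sum_xf(x)f'(x)$, $*$ is the convolution for the counting measure, and $\nabla_if(x)=f(x+ae_i)-f(x)$. We write $f(x)=\ell^{-3}\sum_k\hat f(k)e^{ik\cdot x}$, with $k\in(2\pi/\ell)\ZZ^3\cap[-\pi/a,\pi/a]^3$. Distances are taken on the torus.

Let $\hat v(k)=4\pi\chi(k)/k^2$ for $k\ne0$ and $\hat v(0)=0$. As $v$ is the convolution of $G_\ell$ with a Schwartz function,
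\begin{equation}\label{eq:v}
 |\nabla^sv(x)|\le C\langle x\rangle^{-1-s}\quad(s=0,1,2),\qquad \sum_x|\nabla v(x)|^2\le C,\qquad\sum_x|\nabla^2v(x)|\le C\tau .
\end{equation}
Take a smooth real radial $\tilde\chi$, supported in $\{|k|<\pi/a\}$ and equal to $1$ on the support of $\chi$. Set $\nu(x)=N^{-3}\sum_k\tilde\chi(k)\int e^{ik\cdot(x-y)}d\mu'(y)$. Then $\nu$ is real, $\sum_x|\nu(x)|\le CZ$ by Poisson summation, and $v*\nu$ is the nuclear potential.

The Foldy--Wouthuysen matrix $\mathfrak u=(\omega+\mathfrak d\beta)/\sqrt{2\omega(\omega+\mathfrak m)}$ is smooth, periodic and unitary, and $\mathfrak u^*\mathfrak d\mathfrak u=\omega\beta$. For $|p|\le1$ its first two columns are \eqref{eq:u}. We introduce the fields $b=\mathfrak u(p)^*\psi$, indexed by $\xi=(x_\xi,\sigma)$. Let $\Omega$ be the vector killed by $b_{x,1},b_{x,2}$ (electrons) and by $b^*_{x,3},b^*_{x,4}$ (positrons). We call these operators \emph{annihilators} and their adjoints \emph{creators}. Let $\cN$ be the number of electrons plus positrons. Up to a constant independent of $\mu$, the operator $\mathbb H/(m_0c^2)$ is
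\[
 \sH=\sH_0+\eps\sW,\qquad\sW=\frac\alpha2(\rho,v*\rho)-(\rho,v*\nu),
\]
where $\sH_0\ge\cN$ gives the energy $\omega(p)$ to each electron and each positron. Define
\[
 B_{\xi\eta}=b_\xi^*b_\eta,\qquad n(x)=\sum_\sigma b^*_{x,\sigma}b_{x,\sigma}-2,
\]
and the electrostatic energy, potential and field of the charges $n$,
\[
 \sU=\frac\alpha2(n,v*n)-(n,v*\nu),\qquad\phi=v*(\alpha n-\nu),\qquad F=\nabla\phi .
\]
These three operators commute with each other. We have $n(x)\Omega=0$, $\sum_xn(x)=Q$ and $\sum_yF(y)=0$.

Fix a shortest lattice path between any two sites, in a translation-invariant way. Then $f(x)-f(x')$ is a signed sum of values of $\nabla f$ along the path. We use this as follows. Let $O(x)=\sum k(x,\xi,\eta)B_{\xi\eta}$ have a translation-invariant and rapidly decaying kernel, and assume that $\sum_xO(x)=0$. Then $\sum_xk(x,\xi,\eta)=0$, so
\begin{equation}\label{eq:div}
 \sum_xf(x)O(x)=\sum k(x,\xi,\eta)\big(f(x)-f(x_\xi)\big)B_{\xi\eta}=\sum_y\nabla f(y)\cdot O'(y),
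\end{equation}
where $O'(y)$ does not depend on $f$ and again has such a kernel. By charge conservation, this applies to $\rho(x)-n(x)$ and to $e^{it\sH_0}n(x)e^{-it\sH_0}-n(x)$.

\subsection{An algebra of diagrams}

\begin{definition}
A \emph{diagram} with $J$ pairs, $r$ fields and $s$ lines is an operator
\begin{equation}\label{eq:diagram}
 \sum k\ \prod_{i=1}^sw_i(z_i-z_i')\ B_{\xi_1\eta_1}\cdots B_{\xi_J\eta_J}\,F(y_1)\cdots F(y_r).
\end{equation}
Each $w_i$ is a component of $\nabla^2v$, and each $F$ is a component of the field. The sum runs over the \emph{points} $\xi_i,\eta_i,y_i,z_i,z_i'$, and $k$ is a function of the points, independent of $\nu$ and $\eps$. The points are partitioned into \emph{clusters} so that:
\begin{enumerate}
\item $\xi_i$ and $\eta_i$ belong to the same cluster;
\item the graph with the clusters as vertices and the lines $\{z_i,z_i'\}$ as edges is connected;
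\item $k$ does not change when one cluster is translated;
\item $|k|\le C_t(1+d)^{-t}$ for all $t$, where $d$ is the largest diameter of a cluster.
\end{enumerate}
We write $X\in\gA_m$ if $X$ is a finite sum of diagrams with $r+s\le m$ and of a constant $\mathcal O(\tau^mN^3)$ independent of $\nu$ and $\eps$. It is understood that the number of diagrams, their numbers of points and the $C_t$ are bounded uniformly in $N$ and $\alpha$. The \emph{degree} of $X$ is the largest $r$ in this representation.
\end{definition}

An element of $\gA_m$ commutes with $Q$ and is a polynomial $X[\nu]$ in the real function $\nu$. It changes $\cN$ and $\sH_0$ by bounded amounts. Summing \eqref{eq:diagram} over the $z_i,z_i'$ gives a translation-invariant kernel $\mathcal K(\xi,\eta,y)$. If we sum the lines of a spanning tree with \eqref{eq:v} and bound the other lines by a constant, we find
\begin{equation}\label{eq:K}
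 N^{-3}\sum|\mathcal K(\xi,\eta,y)|\prod_i\langle x_{\xi_i}-x_{\eta_i}\rangle^t\le C_t\tau^s\qquad\text{for all }t .
\end{equation}
We have $\sH_0\in\gA_0$. Applying \eqref{eq:div} to $\rho-n$ gives
\begin{equation}\label{eq:WU}
 \sW-\sU=\frac12\sum_y\big(F(y)\cdot O'(y)+O'(y)\cdot F(y)\big)+\frac\alpha2\sum_{y,y',i,l}O_i'(y)\,\nabla_i^y\nabla_l^{y'}v(y-y')\,O_l'(y').
\end{equation}
For $f\in C_c^\infty(\R)$ with $f(E)=\int\check f(t)e^{itE}dt$, let
\[
 f\{X\}:=\int\check f(t)X(t)\,dt,\qquad X(t):=e^{it\sH_0}Xe^{-it\sH_0}.
\]
This operation multiplies the matrix element of $X$ from the energy $E$ to the energy $E'$ of $\sH_0$ by $f(E'-E)$.

\begin{lemma}\label{lem:algebra}
The operator $\sW-\sU$ is in $\gA_1$, with degree at most $1$. Let $X\in\gA_m$ and $X'\in\gA_{m'}$ have degrees at most $r$ and $r'$. Then:
\begin{enumerate}
\item $X^*$ and $f\{X\}$ are in $\gA_m$, with degree at most $r$;
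\item $[X,X']\in\gA_{m+m'}$, with degree at most $r+r'$;
\item $[\sU,X]\in\gA_{m+1}$, with degree at most $r+1$;
\item $f\{\sU\}-f(0)\sU\in\gA_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Leibniz' rule and the relations
\begin{align}
 [B_{\xi\eta},B_{\xi'\eta'}]&=\delta_{\eta\xi'}B_{\xi\eta'}-\delta_{\xi\eta'}B_{\xi'\eta},\label{eq:c1}\\
 [F(y),B_{\xi\eta}]&=\alpha\big(\nabla v(y-x_\xi)-\nabla v(y-x_\eta)\big)B_{\xi\eta},\label{eq:c2}\\
 [\sU,B_{\xi\eta}]&=B_{\xi\eta}\big(\phi(x_\xi)-\phi(x_\eta)+\alpha v(0)-\alpha v(x_\xi-x_\eta)\big).\label{eq:c3}
\end{align}
The first one merges two clusters. In the other two we write the differences of $\nabla v$ and of $\phi$ along the path from $x_\eta$ to $x_\xi$. Then \eqref{eq:c2} replaces a field by a line from $y$ to the cluster of the pair. Relation \eqref{eq:c3} adds a field to that cluster, or multiplies $k$ by a bounded function of $x_\xi-x_\eta$.

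In particular, fields can always be moved to the right without increasing $r+s$ or $r$. This gives the claims on \eqref{eq:WU} and on $X^*$. In each term of $[X,X']$, one application of \eqref{eq:c1} or \eqref{eq:c2} connects the two graphs. This gives (2), and \eqref{eq:c3} gives (3).

The kernel of $e^{it\omega\beta}$ decays rapidly, with constants growing polynomially in $t$. So $B_{\xi\eta}(t)$ is a combination of pairs which we put in the same cluster. By \eqref{eq:div}, $F(y)(t)-F(y)$ is a sum of lines from $y$ to a new cluster containing one pair. Thus $X(t)$ is a sum of diagrams with $r+s\le m$ and no more fields than $X$. Their shapes do not depend on $t$, and their constants grow polynomially. As $\check f$ is a Schwartz function, (1) follows. Finally $\sU(t)-\sU=i\int_0^t[\sH_0,\sU](t')\,dt'$ and $[\sH_0,\sU]\in\gA_1$, which gives (4).
\end{proof}

We shall use two more operations.

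\emph{Normal ordering.} Expand $B_{\xi_1\eta_1}\cdots B_{\xi_J\eta_J}$ by Wick's theorem with respect to $\Omega$. The contractions are Kronecker symbols, so they merge clusters. The contracted pairs form closed chains, which are summed, and open chains, each of which leaves one $b^*$ and one $b$ in the same cluster. Hence every diagram is a constant plus a finite sum of \emph{normal diagrams} with the same $r$ and $s$. These are defined as in \eqref{eq:diagram}, with the product of the pairs normally ordered.

\emph{Symmetries.} The $48$ symmetries $R$ of the cube act on spinors in the usual way, the inversion acting by $f(x)\mapsto\beta f(-x)$. They commute with $\mathfrak d$ and $\mathfrak u$. With $\Gamma_R$ their second quantization, put $X^R[\nu]=\Gamma_RX[\nu\circ R]\Gamma_R^*$. This map preserves $\gA_m$ and the degree. We say that $X$ is \emph{invariant} if $X^R=X$ for all $R$. The operators $\sH_0$, $\sW$ and $\sU$ are invariant. The inversion acts trivially on the spin of the electrons.

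We call $X$ \emph{reduced} if $X[0]\Omega=X[0]^*\Omega=0$. The operators $\sH_0$ and $\sU$ are reduced. Reduced operators and invariant operators are both stable under commutators and under $f\{\cdot\}$. The bounds for reduced operators contain no power of the volume. Let $\cF=\sum_y|F(y)|^2$ and $\one_M=\one(\cN\le M)$.

\begin{lemma}\label{lem:bounds}
Let $X\in\gA_m$.
\begin{enumerate}
\item If $X$ has degree at most $1$, then $\|X\|\le C\tau^mN^4$.
\item If $X$ is reduced and has degree at most $1$, then
\[
|\langle\Psi,X\Psi\rangle|\le C\tau^m\|\cN^{1/2}\Psi\|\big(\|\cN^{1/2}\Psi\|+\|\cF^{1/2}\Psi\|\big).
\]
\item If $X$ is reduced, then $\|X\one_M\|\le C_M\tau^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (1) follows from \eqref{eq:K} and $\|F(y)\|\le CN$.

For (2) and (3), we write $X$ with normal diagrams and fix the relative positions of the points. By \eqref{eq:K}, $X$ is a constant plus a combination, of total weight $\mathcal O(\tau^m)$, of sums over all translates of a monomial $O\,F(y_1)\cdots F(y_r)$. Here $O$ is a product of creators followed by annihilators.

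Call a monomial \emph{good} if it has the form $AGA'$, where $A$ is a creator or a field, $A'$ is an annihilator or a field, and $G$ is the product of the other factors. Let $r\ge1$. If $O$ contains a creator, the monomial is good. If not, we move $F(y_1)$ to the left. The commutator is a bounded multiple, independent of $\nu$, of $O\,F(y_2)\cdots F(y_r)$, and we treat it by induction on $r$. The reordered monomial is good unless $O=1$ and $r=1$, in which case its translates sum to zero.

We obtain $X=X_{\rm good}+X'$, where $X'$ does not depend on $\nu$ and consists of a constant, a polynomial in the creators and a polynomial in the annihilators. Good monomials are reduced. Hence $X'\Omega=X'^*\Omega=0$, which forces $X'=0$.

For the translates of a good monomial,
\[
 \sum_y|\langle\Phi,A_yG_yA_y'\Psi\rangle|\le\Big(\sum_y\|A_y^*\Phi\|^2\Big)^{1/2}\Big(\sum_y\|G_yA_y'\Psi\|^2\Big)^{1/2},
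\]
and each of $\sum_yA_yA_y^*$ and $\sum_yA_y'^*A_y'$ is bounded by $\cN$ or by $\cF$. In degree at most $1$ we have $\|G_y\|\le1$, and at most one of $A,A'$ is a field. This gives (2). On $\Ran\one_M$ we have $\sum_x|\alpha n(x)-\nu(x)|\le C_M$, so $F(y)$ and $\cF$ are bounded there by \eqref{eq:v}. This gives (3).
\end{proof}

\subsection{Dressing of the vacuum}

\begin{proposition}\label{prop:dress}
Fix an integer $\bar m\ge4K+5$. For $1\le m\le\bar m$ there are constants $\mathsf e_m$ independent of $\nu$, anti-self-adjoint $S_m\in\gA_m$, and self-adjoint, invariant, reduced $Y_m\in\gA_m$ of degree at most $1$, with the following properties. If $S=\sum\eps^mS_m$, $\mathsf e=\sum\eps^m\mathsf e_m$ and
\[
 \widetilde\sH=\sH_0+\eps\sU+\sum_{m=1}^{\bar m}\eps^mY_m,
\]
then $e^{-S}\sH e^S$ and $\mathsf e+\widetilde\sH$ have the same Taylor polynomial of degree $\bar m$ in $\eps$. Moreover
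\begin{equation}\label{eq:dress}
 \|e^{-S}\sH e^S-\mathsf e-\widetilde\sH\|\le C\eps^5,\qquad\widetilde\sH\ge(1-C\eps\tau^2)\sH_0-C\eps .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Construction.} We choose the $S_m$ recursively, invariant and of degree $0$. In the commutator expansion of $e^{-S}\sH e^S$, the coefficient of $\eps^m$ is $[\sH_0,S_m]+X_m+\delta_{m1}\sU$. Here $X_1=\sW-\sU$, and $X_m$ depends only on $S_1,\dots,S_{m-1}$. By Lemma \ref{lem:algebra}, $X_m\in\gA_m$ is self-adjoint, invariant and of degree at most $1$.

Let $X_m^0$ be the part of $X_m$ without fields. As the fields stand on the right, $X_m[0]\Omega=X_m^0\Omega$. The components of this vector have energy $0$, or energy in a bounded interval $[1,E_m]$. Take a real $f\in C_c^\infty((\frac12,\infty))$ with $f(E)=1/E$ on $[1,E_m]$. Let $A=f\{X_m^0\}$ and $\mathsf e_m=\langle\Omega,X_m^0\Omega\rangle$. Since $A^*$ lowers the energy, $A^*\Omega=0$, and
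\[
 [\sH_0,A^*-A]\,\Omega=-(X_m[0]-\mathsf e_m)\Omega .
\]
Let $S_m$ be the average of $(A^*-A)^R$ over $R$. It satisfies the same equation, so $Y_m=[\sH_0,S_m]+X_m-\mathsf e_m$ is reduced. Note that $S_m$ only connects energies which differ by more than $\frac12$.

\textbf{Step 2. Remainder.} We stop the expansion at $\bar m$ commutators. Since $e^S$ is unitary, the error is bounded by the norm of the next commutator. That commutator and the other discarded terms form a finite sum of terms $\eps^mX$, with $m>\bar m$ and $X\in\gA_m$ of degree at most $1$. By Lemma \ref{lem:bounds}(1), their norm is at most $C(\eps\tau)^{\bar m+1}N^4\le C\eps^5$.

\textbf{Step 3. Lower bound.} Since $\hat v\ge0$ and $k^2\hat v^2\le4\pi\hat v$,
\[
 \cF\le C\big(\alpha n-\nu,v*(\alpha n-\nu)\big)\le C\big(\alpha(n,v*n)+1\big),\qquad\sU\ge\frac\alpha2(n,v*n)-C\cN .
\]
By Lemma \ref{lem:bounds}(2), $\sum\eps^mY_m\ge-t\eps\cF-C_t\eps\tau^2\cN$ for every $t>0$. For $t$ small, the term $t\eps\cF$ is absorbed by $\eps\sU$, up to $C\eps(\cN+1)$. As $\cN\le\sH_0$, \eqref{eq:dress} follows.
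\end{proof}

\subsection{Separation of the slow electrons}
Fix $\delta\in(0,\frac14)$ so small that $\omega(p)\le1+3\delta$ implies $|p|\le\frac12$. In the sector $Q=q$, let
\[
 \Pi=\one(\sH_0\le q+\delta),\qquad\Pi'=\one(\sH_0\le q+3\delta),\qquad\Pi^\perp=1-\Pi .
\]
A state of charge $q$ containing a positron has $\sH_0\ge q+2$. So the states in $\Ran\Pi'$ consist of $q$ electrons with momenta $|p_i|\le\frac12$. Let $\theta\in C_c^\infty((-2\delta,2\delta))$ be real and even, with $\theta=1$ on $[-\delta,\delta]$.

\begin{proposition}\label{prop:normal}
There are self-adjoint, invariant, reduced operators $\sZ_1=\theta\{\sW\}-\mathsf e_1$ and $\sZ_m\in\gA_m$, $m=2,3,4$, which do not depend on $q$ and change $\sH_0$ by at most $2\delta$, such that $\sZ=\sum_{m=1}^4\eps^m\sZ_m$ has the following properties.
\begin{enumerate}
\item For fixed $N$ and any fixed real $\nu$, $\sH$ is unitarily equivalent to $\mathsf e+\sH_0+\sZ+\mathcal O(\eps^5)$ as $\eps\to0$.
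\item In the sector $Q=q$, $\widetilde\sH$ is unitarily equivalent to an operator $\sH'$ with
\begin{equation}\label{eq:normal}
 \|(\sH'-\sH_0-\sZ)\Pi\|\le C(\eps\tau)^5,\qquad\Pi^\perp\sH'\Pi^\perp\ge\big(q+\tfrac34\delta\big)\Pi^\perp .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We look for an anti-self-adjoint $S'=\sum_{m=1}^4\eps^mS_m'$, with $S_m'\in\gA_m$ invariant and reduced. The coefficient of $\eps^m$ in $e^{-S'}\widetilde\sH e^{S'}$ is $[\sH_0,S_m']+X_m'$. Here $X_1'=\sU+Y_1$, and for $m\ge2$ the operator $X_m'\in\gA_m$ depends only on $S_1',\dots,S_{m-1}'$. All the $X_m'$ are self-adjoint, invariant and reduced.

Let $f\in C_c^\infty(\R)$ be real and odd, and equal to $(1-\theta(E))/E$ on an interval containing the energy transfers of $X_m'$. Put $S_m'=-f\{X_m'\}$. It belongs to $\gA_m$ by Lemma \ref{lem:algebra}, also for $m=1$ since $f(0)=0$. The coefficient becomes $\sZ_m=\theta\{X_m'\}$. As $X_1'=\sW+[\sH_0,S_1]-\mathsf e_1$ and $\theta\{S_1\}=0$, $\sZ_1$ has the stated form. This proves (1).

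For (2), let $S''=\one_MS'\one_M$ and $\sH'=e^{-S''}\widetilde\sH e^{S''}$. Lemma \ref{lem:bounds}(3) gives $\|S''\|\le C\eps\tau$ and $\|\widetilde\sH\one_M\|\le C$. So the $i$-fold commutator of $\widetilde\sH$ with $S''$ is $\mathcal O((\eps\tau)^i)$ for $i\ge1$. In particular $\|\sH'-\widetilde\sH\|\le C\eps\tau$, and \eqref{eq:dress} gives the second bound in \eqref{eq:normal}.

We expand $\sH'$ up to four commutators, with an error $\mathcal O((\eps\tau)^5)$. The operators $\widetilde\sH$ and $S'$ change $\cN$ by bounded amounts. Hence, if $M$ is a large enough constant, $S''$ may be replaced by $S'$ when these commutators act on $\Ran\Pi$. The terms of order at most $4$ then give $\sH_0+\sZ$. The other terms are of the form $\eps^mX$ with $m\ge5$ and $X\in\gA_m$ reduced, and Lemma \ref{lem:bounds}(3) applies to them.
\end{proof}

\section{Error bound between the QED and the no-pair levels}\label{sec:error}

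This section contains the proof of Theorem \ref{th:box}. On $\bigwedge^qL^2(\mathbb T_\ell;\CC^2)$, let
\[
 \sW_\infty=\alpha\sum_{i<l}G_\ell(x_i-x_l)-\sum_i(G_\ell*\mu')(x_i).
\]
For a mass $m_*$ near $1$, let $T_{m_*}(p)=\sqrt{m_*^2+p^2}-m_*$ and $\sW_{m_*}=\bu^*\sW_\infty\bu$, where $\bu=\bigotimes_iu(p_i/m_*)$. The no-pair Hamiltonian of the free picture, with mass $m_*$ and coupling $\eps_*$, is
\begin{equation}\label{eq:B}
 \mathsf B=\sum_iT_{m_*}(p_i)+\eps_*\sW_{m_*}.
\end{equation}
Using plane waves, we identify $\Ran\Pi$ and $\Ran\Pi'$ with the subspaces $\sum_iT_1(p_i)\le\delta$ and $\sum_iT_1(p_i)\le3\delta$ of this Hilbert space. Between such states the momentum transfers satisfy $|k|\le1$. So $\chi(k)=1$, and conservation of momentum modulo $2\pi/a$ in a two-body term is exact conservation.

Let $\cM:=\eps^2+|\bp|^2$. An operator $X$ is called \emph{negligible} if
\[
 |\langle\Psi,X\Psi\rangle|\le C\eps\tau^5\|\cM\Psi\|^2\qquad\text{for all }\Psi\in\Ran\Pi .
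\]
For instance $\eps\tau|\bp|^4$, $(\eps\tau)^3\cM$ and $(\eps\tau)^5$ are negligible.

\subsection{Structure of the normal form}
Let $\mathfrak F_q$ be the space of states with $q$ electrons and no positron. Since $\langle\Omega,\rho(x)\Omega\rangle=0$, Wick's theorem writes $\sW-\mathsf e_1$ as the normally ordered interaction plus a one-body exchange term. The kernel of the latter is $v(x-y)$ times a rapidly decaying function of $x-y$. On $\mathfrak F_q$ it acts as $\sum_i\Sigma_1(p_i)$ for a $2\times2$ matrix $\Sigma_1(p)$. Therefore
\begin{equation}\label{eq:first}
 \Pi'(\sW-\mathsf e_1)\Pi'=\Pi'\Big(\sum_i\Sigma_1(p_i)+\sW_1\Big)\Pi',\qquad\Pi\sZ_1\Pi=\Pi(\sW-\mathsf e_1)\Pi .
\end{equation}

\begin{lemma}\label{lem:structure}
For $m=2,3,4$, the compression of $\sZ_m$ to $\mathfrak F_q$ is
\begin{equation}\label{eq:structure}
 \langle\Omega,\sZ_m\Omega\rangle+\sum_i\Sigma_m(p_i)+\mathsf V_m+\mathsf R_m,\qquad\mathsf V_m=\alpha^2\sum_{i<l}v_m(x_i-x_l)-\alpha\sum_i(v_m*\nu)(x_i).
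\end{equation}
The functions $\Sigma_m$ and $v_m$ do not depend on $q$ and $\nu$, and:
\begin{enumerate}
\item $\Sigma_m(p)=\sum_h\check\Sigma_m(h)e^{-ih\cdot p}$ with $\sum_h|\check\Sigma_m(h)|\langle h\rangle^4\le C\tau^m$;
\item $v_m$ is even, $\hat v_m(0)=0$, $|\hat v_m(k)|\le C\tau^m|k|^{-2}$, and $\frac12(\nu,v_m*\nu)$ is the part of $\langle\Omega,\sZ_m\Omega\rangle$ which is quadratic in $\nu$;
\item $|\langle\Phi,\mathsf R_m\Psi\rangle|\le C\tau^m\|\cM^{1/2}\Phi\|\,\|\cM^{1/2}\Psi\|$ for $\Phi,\Psi\in\Ran\Pi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sZ_m$ with normal diagrams. Those with $J=0$ and $r=1$ vanish, because $\sum_yF(y)=0$. Those with $J=0$ and $r=2$ add up to $\frac12(\alpha n-\nu,v_m*(\alpha n-\nu))$, with $v_m$ even and $|\hat v_m|\le C\tau^mk^2\hat v^2$ by \eqref{eq:K}. This gives (2). On $\mathfrak F_q$ this term is the sum of $\frac12(\nu,v_m*\nu)$, of $\mathsf V_m$, and of a self-energy $\frac12\alpha^2v_m(0)=\mathcal O(\tau^m)$ per electron, which we include in $\Sigma_m$.

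Consider the other diagrams. On $\mathfrak F_q$ the field is the multiplication operator
\[
 F(y)=\sum_Ae_A\nabla v(y-x_A).
\]
The \emph{source} $A$ is either an electron, with $e_A=\alpha$, or a site $x_A$, with $e_A=-\nu(x_A)$. Thus $\sum_A|e_A|\le C$. A normally ordered product of pairs has a nonzero compression only if all its indices are electronic. It then acts as the sum, over distinct electrons $i_1,\dots,i_J$, of $\prod_l(|\xi_l\rangle\langle\eta_l|)_{i_l}$.

Fix these electrons and the source of each field. Apart from the factors $e_A$, the corresponding term is
\begin{equation}\label{eq:term}
 \sum_h\mathsf t_h\,G_h(x).
\end{equation}
Here $\mathsf t_h$ translates the electron $i_l$ by $h_l=x_{\xi_l}-x_{\eta_l}$. The function $G_h$ is matrix-valued, and it is translation invariant in the positions of the electrons and sites involved. We distinguish three cases.

If no electron is involved, the term is a constant independent of $q$. Taking $q=0$, we see that all the constants add up to $\langle\Omega,\sZ_m\Omega\rangle$.

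If one electron and nothing else is involved, $G_h$ is constant and the term goes into $\Sigma_m$. The bound (1) follows from \eqref{eq:K}. When $J=0$ we also use that $r\geq2$ and that $\nabla v$ is square summable.

The remaining terms form $\mathsf R_m$. Each involves an electron $i$ and another electron or site $A$, and has $J\ge1$ or $r\ge3$. Fix the relative positions of the points and sum over their common translation $y$. Each pair gives a Kronecker symbol in $y$, and each field gives a factor bounded by $C\langle y-y'\rangle^{-2}$. In both cases the center $y'$ is the position of the electron or site concerned, plus a fixed shift. Let $y_1$ and $y_2$ be centers belonging to $i$ and $A$. If $J\ge1$, only one $y$ contributes, and we use $\langle y-y_1\rangle^{-2}\langle y-y_2\rangle^{-2}\le C\langle y_1-y_2\rangle^{-2}$. If $r\ge3$, the Cauchy--Schwarz inequality gives
\[
 \sum_y\prod_{l=1}^3\langle y-y_l\rangle^{-2}\le C\Big(\sum_y\langle y-y_1\rangle^{-4}\langle y-y_2\rangle^{-4}\Big)^{1/2}\le C\langle y_1-y_2\rangle^{-2}.
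\]
By \eqref{eq:K}, we conclude that
\[
 |G_h(x)|\le\sum_z\varphi_h(z)\langle x_i-x_A-z\rangle^{-2},\qquad\varphi_h\ge0,\qquad\sum_{h,z}\varphi_h(z)\le C\tau^m .
\]
Hardy's inequality on the periodic lattice reads $\|\langle x-z\rangle^{-1}f\|\le C(\|\nabla f\|+\ell^{-1}\|f\|)$. Since $\ell^{-1}\le C\eps$ and $\mathsf t_h$ commutes with $\cM$, it gives (3).
\end{proof}

By this lemma and Lemma \ref{lem:kernel}(a), the operators $\eps^3\mathsf R_3$, $\eps^4\mathsf R_4$ and $\eps^4\mathsf V_4$ are negligible. The bound (3) is not sufficient for $\mathsf R_2$, since a potential $\eps^2|x|^{-2}$ is as large as the fine structure. Such a potential would come from an electric dipole moment of the dressed electron, which is forbidden by parity.

\begin{lemma}\label{lem:R2}
The operator $\eps^2\mathsf R_2$ is negligible.
\end{lemma}

\begin{proof}
Now $r+s\le2$, so all terms of $\mathsf R_2$ have $J\ge1$.

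\textbf{Step 1. Contact terms.} If $J\ge2$, then \eqref{eq:K} gives $|G_h|\le\varphi_h(x_{i_1}-x_{i_2})$ with $\sum_{h,z}\varphi_h(z)\le C\tau^2$. Next let $J=1$, with electron $i$, and suppose that there are two fields with sources $A,A'\ne i$. Then $s=0$, so there is only one cluster. Hence $|G_h|\le C_h(\langle x_i-x_A\rangle^{-4}+\langle x_i-x_{A'}\rangle^{-4})$ with $\sum_hC_h\le C$. In both cases $|G_h|$ is bounded by summable potentials, whose Fourier transforms are bounded. By the Cauchy--Schwarz inequality and Lemma \ref{lem:kernel}(c), the expectation of \eqref{eq:term} is at most $C\tau^2\eps^{-1}\|\cM\Psi\|^2$.

\textbf{Step 2. Dipole terms.} In the remaining terms $J=1$, and exactly one field $F(y)$ has a source $A\ne i$. So $G_h$ is a function of $x_i-x_A$.

If there is one cluster, then $G_h=\sum_y\varphi_h(y-x_i)\nabla v(y-x_A)$, with $\varphi_h(z)$ rapidly decaying in $(h,z)$. Indeed a line, or a field with source $i$, is then a bounded function of the relative positions in the cluster. If there are two clusters, then $r=s=1$. When $y$ and the pair lie in the same cluster, the other cluster is just an end of the line, and the term vanishes because $\sum_z\nabla^2v(z)=0$. Otherwise $G_h$ has the same form as before, with $\varphi_h$ replaced by the convolution of a rapidly decaying function with $\nabla^2v$.

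Let $d_l(k)=e^{iak_l}-1$. We have shown that $\hat G_h(k)$ is the product of a Lipschitz function, with norm rapidly decaying in $h$, and of either $\hat v(k)$ times one factor $d_l(\pm k)$, or $\hat v(k)^2$ times three such factors. As $d_l(k)+d_l(-k)=\mathcal O(k^2)$,
\begin{equation}\label{eq:odd}
 \hat G_h(0)=0,\qquad|\hat G_h(k)|\le\frac{C_h}{|k|},\qquad|\hat G_h(k)+\hat G_h(-k)|\le C_h,\qquad\sum_hC_h\langle h\rangle\le C .
\end{equation}

\textbf{Step 3. Parity.} For $q=1$ and $\nu=0$, \eqref{eq:structure} reduces to $\Sigma_m(p)$, which is therefore invariant. The constant in \eqref{eq:structure} and $\mathsf V_2$ are also invariant under the inversion. So $\mathsf R_2$ is invariant under it, and we may replace each term of $\mathsf R_2$ by the mean of this term and of its inverted image. The bounds of Step 1 are unchanged. With $x=x_i-x_A$, a dipole term becomes
\[
 \frac12\sum_h\Big(G_h(x)+G_h(-x)+(\mathsf t_h-1)G_h(x)+(\mathsf t_{-h}-1)G_h(-x)\Big).
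\]
By \eqref{eq:odd}, Lemma \ref{lem:kernel}(c) applies to $G_h(x)+G_h(-x)$. Lemma \ref{lem:kernel}(b) applies to the other two terms, and $\|\cM^{1/2}(\mathsf t_{\pm h}-1)\Psi\|\le|h|\,\|\cM\Psi\|$. The expectation is therefore at most $C\eps^{-1}\|\cM\Psi\|^2$.
\end{proof}

\subsection{Renormalization of the mass and of the charge}

\begin{lemma}\label{lem:mass}
For $1\le m\le4$ there are real numbers $\mathsf r_m,\mathsf s_m=\mathcal O(\tau^m)$, with $\mathsf s_1=\mathcal O(1)$, such that
\[
 |\Sigma_m(p)-\mathsf r_m-\mathsf s_mp^2|\le C\tau^m|p|^4 .
\]
\end{lemma}

\begin{proof}
The matrix $\Sigma_m(p)$ is the compression of $\sW-\mathsf e_1$ or of $\sZ_m$ for $q=1$ and $\nu=0$. So it is Hermitian, even in $p$, and covariant under the rotations of the cube. Since $N$ is odd, we may take $h$ in the centered cube. This extends $\Sigma_m$ to a function on $\R^3$ with the same symmetries. Its $C^4$ norm is $\mathcal O(\tau^m)$, and $\mathcal O(1)$ for $m=1$.

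Write $\Sigma_m=f_0+\mathbf f\cdot\bm\sigma$. Odd Taylor coefficients at $p=0$ vanish. The rotations of the cube force $\mathbf f(0)=0$, and they force the Hessian of $f_0$ to be a multiple of the identity. The tensor $\partial_l\partial_{l'}f_i(0)$ is invariant too. By the half turns about the axes, it vanishes unless $i,l,l'$ are distinct. In that case the quarter turn about the $i$-th axis changes its sign. So it is zero, and Taylor's formula concludes the proof.
\end{proof}

\begin{lemma}\label{lem:charge}
There are real numbers $\mathsf z_2,\mathsf z_3=\mathcal O(1)$ such that $|\hat v_m(k)-\mathsf z_m\hat v(k)|\le C$ for $m=2,3$ and all $k$. Moreover $\mathsf z_2\le-1/C$.
\end{lemma}

\begin{proof}
We identify $v_2$ and $v_3$ through the energy of the polarized vacuum. Fix $N$. Each $\sZ_m\Omega$ is a multiple of $\Omega$, since $\sZ_m$ changes $\sH_0$ by less than $1$. By Proposition \ref{prop:normal}(1), the lowest eigenvalue of $\sH$ on the whole Fock space is $\mathsf e+\sum_m\eps^m\langle\Omega,\sZ_m\Omega\rangle+\mathcal O(\eps^5)$.

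This eigenvalue also equals $\mathcal E(\eps\alpha,-\eps\,v*\nu)$, where $\mathcal E(t,\varphi)$ is the lowest eigenvalue of $\sH_0+\frac t2(\rho,v*\rho)+(\rho,\varphi)$. The function $\mathcal E$ is analytic near $(0,0)$. For $t=0$ the ground state is the Slater determinant with density matrix $\gamma_\varphi=\one_{(-\infty,0)}(\mathfrak d+\varphi)$. With $\rho_\varphi(x)=\Tr_{\CC^4}\gamma_\varphi(x,x)-2$, first-order perturbation theory gives
\begin{align*}
 \partial_{\varphi(x)}\mathcal E(0,\varphi)&=\rho_\varphi(x),\\
 \partial_t\mathcal E(0,\varphi)&=\frac12(\rho_\varphi,v*\rho_\varphi)+\frac12\sum_{x,y}v(x-y)\Tr_{\CC^4}\big[\gamma_\varphi(x,y)(1-\gamma_\varphi)(y,x)\big].
\end{align*}

Write $\gamma_\varphi$ as a contour integral around the negative band, and expand the resolvent. On the contour, $(\mathfrak d(p)-z)^{-1}$ is smooth and periodic. So the coefficients of $1$, $\varphi(x_1)$ and $\varphi(x_1)\varphi(x_2)$ in $\gamma_\varphi(x,y)$ decay rapidly in all mutual distances, uniformly in $N$. Hence $\rho_\varphi=-\varpi_0*\varphi+\mathcal O(\varphi^2)$, and the quadratic part of the last term above is $\frac12(\varphi,\varpi_1*\varphi)$. The functions $\varpi_0,\varpi_1$ are real, rapidly decaying and invariant under the symmetries of the cube.

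A small constant $\varphi$ does not change $\gamma_\varphi$, so $\hat\varpi_i(0)=0$. By symmetry, $\hat\varpi_i(k)=\mathsf p_ik^2+\mathcal O(k^4)$ with $\mathsf p_i=\mathcal O(1)$. We now compare the terms of order $\eps^2$ and $\eps^3$ which are quadratic in $\nu$. As $\nu$ is arbitrary, Lemma \ref{lem:structure}(2) gives
\[
 v_2=-v*\varpi_0*v,\qquad v_3=\alpha\,v*(\varpi_0*v*\varpi_0+\varpi_1)*v .
\]
The first claim follows, since $k^2\hat v(k)=4\pi$ for $0<|k|\le1$.

Finally, let $\gamma_0(p)=\one_{(-\infty,0)}(\mathfrak d(p))$. By second-order perturbation theory,
\[
 \hat\varpi_0(k)=\frac{a^3}{N^3}\sum_p\frac{\Tr_{\CC^4}\big(\gamma_0(p+k)-\gamma_0(p)\big)^2}{\omega(p+k)+\omega(p)} .
\]
For small $k$, the terms with $|p|\le\frac12$ contribute at least $k^2/C$. So $\mathsf p_0\ge1/C$ and $\mathsf z_2\le-1/C$.
\end{proof}

We define the rest energy $\mathsf r$, the mass $m_*$ and the coupling $\eps_*$ by
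\begin{equation}\label{eq:ren}
 \mathsf r=1+\sum_{m=1}^4\eps^m\mathsf r_m,\qquad\frac1{m_*}=1+2\sum_{m=1}^4\eps^m\mathsf s_m,\qquad\eps_*=\eps+\alpha\mathsf z_2\eps^2+\alpha\mathsf z_3\eps^3 .
\end{equation}
They do not depend on $q$ and $\nu$. We have $m_*=1+\mathcal O(\eps)$ and $\eps_*=\eps+\mathcal O(\eps^2)$.

\subsection{Comparison of the eigenvalues}

\begin{proof}[Proof of Theorem \ref{th:box}]
Let $\mathsf B$ be given by \eqref{eq:B} and \eqref{eq:ren}. Put $\mathsf h=\Pi\mathsf B\Pi$ on $\Ran\Pi$, and
\[
 \mathsf A=\sH'-\langle\Omega,\sZ\Omega\rangle-q\mathsf r .
\]
We show that both $X=\mathsf A$ and $X=\mathsf B$ satisfy:
\begin{equation}\label{eq:three}
 \Pi X\Pi-\mathsf h\ \text{ and }\ \Pi X\Pi^\perp X\Pi\ \text{ are negligible},\qquad\Pi^\perp X\Pi^\perp\ge\tfrac\delta2\,\Pi^\perp .
\end{equation}

\textbf{Step 1. The low-energy block.} By Lemma \ref{lem:mass},
\[
 \omega(p)+\sum_m\eps^m\Sigma_m(p)=\mathsf r+T_{m_*}(p)+\mathcal O(\eps\tau|p|^4)\qquad\text{for }|p|\le\tfrac12 .
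\]
By Lemmas \ref{lem:charge} and \ref{lem:kernel}(c), $\eps^2\mathsf V_2+\eps^3\mathsf V_3-(\eps_*-\eps)\sW_\infty$ is negligible. Now use \eqref{eq:normal}, \eqref{eq:first}, \eqref{eq:structure} and Lemma \ref{lem:R2}. Up to negligible terms, $\Pi\mathsf A\Pi-\mathsf h$ is the compression of
\begin{equation}\label{eq:last}
 \eps(\sW_1-\sW_{m_*})+(\eps_*-\eps)(\sW_\infty-\sW_{m_*}).
\end{equation}
The smooth function $u(p'/m_*)^*u(p/m_*)-1$ vanishes for $p=p'$ and is even in $(p,p')$. So this function and its derivative in $m_*$ are $\mathcal O(|p-p'|(|p|+|p'|))$. Thus the matrix elements of \eqref{eq:last} are bounded by $C\eps^2\ell^{-3}(|\bp|+|\bp'|)/|k|$. We apply Lemma \ref{lem:kernel}(b) to the functions with Fourier coefficients $|\hat\Psi|$ and $|\bp||\hat\Psi|$. The expectation of \eqref{eq:last} is then at most $C\eps^2\|\cM^{1/2}\Psi\|\|\cM\Psi\|$, so \eqref{eq:last} is negligible.

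\textbf{Step 2. The off-diagonal block.} Let $\Psi\in\Ran\Pi$. Lemma \ref{lem:kernel}(d) gives $\|\Pi^\perp\mathsf B\Psi\|^2\le C\eps\|\cM\Psi\|^2$. For $\mathsf A$, note that $\sZ_m\Psi\in\Ran\Pi'$ and that the $\Sigma_m(p_i)$ commute with $\Pi$. By \eqref{eq:first},
\[
 \Pi^\perp\sZ_1\Psi=\int\check\theta(t)\,e^{it\sH_0}(\Pi'-\Pi)\sW_1e^{-it\sH_0}\Psi\,dt .
\]
So Lemma \ref{lem:kernel}(d) also gives $\|\eps\Pi^\perp\sZ_1\Psi\|^2\le C\eps\|\cM\Psi\|^2$. For $m\ge2$, Lemmas \ref{lem:structure} and \ref{lem:kernel}(a) give $\|\Pi^\perp\sZ_m\Psi\|\le C\tau^m\|\cM^{1/2}\Psi\|$, because $\cM$ is bounded on $\Ran\Pi'$. With \eqref{eq:normal}, this shows that $\Pi\mathsf A\Pi^\perp\mathsf A\Pi$ is negligible.

\textbf{Step 3. The high-energy block.} For $\mathsf A$ we use \eqref{eq:normal} and $|\langle\Omega,\sZ\Omega\rangle|+|\mathsf r-1|\le C\eps\tau$. For $\mathsf B$, Lemma \ref{lem:kernel}(a) implies $|\sW_{m_*}|\le C\cM^{1/2}\le C(1+\sum_iT_1(p_i))$. Hence $\mathsf B\ge(1-C\eps)\sum_iT_1(p_i)-C\eps$. This completes the proof of \eqref{eq:three}.

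\textbf{Step 4. Eigenvalues.} On $\Ran\Pi$ the kinetic energy is comparable to $|\bp|^2$. By Lemma \ref{lem:kernel}(a),
\[
 -C\eps^2\le\mathsf h\le C,\qquad\|\cM\Psi\|\le C\|\mathsf h\Psi\|+C\eps\|\cM^{1/2}\Psi\| .
\]
Hence $\cM^2\le C(\mathsf h^2+\eps^4)$ on $\Ran\Pi$. Let $f_\pm(x)=x\pm C_1\eps\tau^5(x^2+\eps^4)$, with $C_1$ a large constant. By \eqref{eq:three} and the Cauchy--Schwarz inequality,
\[
 \Pi X\Pi\le f_+(\mathsf h),\qquad X\ge\Big(\Pi X\Pi-\frac4\delta\Pi X\Pi^\perp X\Pi\Big)\oplus\frac\delta4\ \ge\ f_-(\mathsf h)\oplus\frac\delta4 .
\]
For small $\eps$ the functions $f_\pm$ have derivative at least $\frac12$ on an interval containing $0$ and the spectrum of $\mathsf h$. The min-max principle gives
\[
 \min\big(f_-(\sigma_j(\mathsf h)),\delta/4\big)\le\sigma_j(X)\le f_+(\sigma_j(\mathsf h))\qquad\text{for }j\le\operatorname{rank}\Pi,
\]
and $\sigma_j(X)\ge\delta/4$ for larger $j$. Suppose that $\sigma_j(\mathsf B)\le C\eps^2$. Then $j\le\operatorname{rank}\Pi$ and $|\sigma_j(\mathsf h)|\le C\eps^2$. So $\sigma_j(\mathsf A)$ and $\sigma_j(\mathsf B)$ both equal $\sigma_j(\mathsf h)+\mathcal O((\eps\tau)^5)$. By \eqref{eq:dress}, the $j$-th eigenvalue of $\sH$ in the sector $Q=q$ is
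\begin{equation}\label{eq:final}
 \mathsf e+\langle\Omega,\sZ[\nu]\Omega\rangle+q\mathsf r+\sigma_j(\mathsf B)+\mathcal O\big((\eps\tau)^5\big).
\end{equation}
This also applies to $q=0$, and to $q=1$ with $\nu=0$. In these two cases $\sigma_1(\mathsf B)=0$. The first three terms of \eqref{eq:final} therefore cancel in \eqref{eq:EQED}, and
\[
 E_j^{\QED}=m_0c^2\Big(\sigma_j(\mathsf B)+\mathcal O\big((\eps\tau)^5\big)\Big).
\]

\textbf{Step 5. Choice of the bare parameters.} The coefficients in \eqref{eq:ren} depend only on $a$, $\chi$, $\alpha$ and $N$. Since $\mathsf z_2$ and $\mathsf z_3$ are bounded, the equation $\eps_*=1/c$ has a solution $\eps=\kappa/c$ with $\kappa=1+\mathcal O(1/c)$. We then set $m_0=1/m_*=1+\mathcal O(1/c)$. In the original units, $m_0c^2\mathsf B$ has mass $m_0m_*=1$ and coupling $c\eps_*=1$. Thus $m_0c^2\sigma_j(\mathsf B)=\lambda_j^L$, and $\lambda_j^L\le E$ implies $\sigma_j(\mathsf B)\le C\eps^2$. Finally $c^2(\eps\tau)^5\le Cc^{-3}(\log c)^5$.
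\end{proof}

\appendix

\section{Some technical estimates}

The first lemma is stated in the units of Section \ref{sec:nopair}.

\begin{lemma}\label{lem:basic}
Let $P=\one_{(0,\infty)}(\D+A)$ be admissible and let $c$ be large.
\begin{enumerate}
\item[(i)] For each $t>0$ and $c\ge c_t$, $\|f\|_{H^1}\le t\|(\D+A-c^2)f\|+C_t\|f\|$.
\item[(ii)] $\D+A\ge c^2-C$ on $\Ran P$.
\item[(iii)] $\|P-\Lambda^+\|\le C/c$ and $\|(P-\Lambda^+)f\|\le Cc^{-2}\|f\|_{H^1}$.
\item[(iv)] $\bP H\bP$ is self-adjoint on $\bP H^1$ and bounded below by $-C$. On this domain, $\|\Psi\|_*\le C(\|\bP H\Psi\|+\|\Psi\|)$. The same holds for $\bL_LH_L\bL_L$, uniformly in $L\ge a/2$.
\item[(v)] Let $D_1,D_2$ be self-adjoint with $|D_1|,|D_2|\ge c^2$, and let $X$ be a bounded operator mapping the domain of $D_2$ into that of $D_1$. Then
\[
\|\one_{(0,\infty)}(D_1)X-X\one_{(0,\infty)}(D_2)\|\le c^{-2}\|D_1X-XD_2\|.
\]
\end{enumerate}
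\end{lemma}

\begin{proof}
For $A=0$, (i) follows from $|p|\le\sqrt{2T}+T/c$. The general case follows by absorbing $\|Af\|$. For $0\le\lambda\le c^2$ we have $|\D-\lambda|\ge T+c^2-\lambda$. So $\|A(\D-\lambda)^{-1}\|<1$ when $0\le\lambda\le c^2-C$, which gives (ii).

For (iii), we use
\[
 P-\Lambda^+=-\frac1{2\pi}\int_\R(\D+A-iz)^{-1}A(\D-iz)^{-1}dz .
\]
As $\|A\D^{-1}\|\le C/c$, both resolvents are $\mathcal O((c^2+|z|)^{-1})$, and the free one commutes with $\nabla$. This gives the second bound. By interpolation, $\||\D+A|^{-1/2}A|\D|^{-1/2}\|\le C/c$. For a self-adjoint invertible $D$ we have $\int_\R\||D|^{1/2}(D-iz)^{-1}f\|^2dz=\pi\|f\|^2$. These two facts give the first bound.

On $\Ran\bP$ the operators $\D_i+A_i-c^2$ commute, and they are bounded below by (ii). By (i) and Hardy's inequality, the rest of $H$ has a small relative bound with respect to their sum. So (iv) follows from the Kato--Rellich theorem. The proof on the torus is the same.

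For (v), let $\Lambda_i^\pm=\one_{(0,\infty)}(\pm D_i)$. Then
\[
 \Lambda_1^-X\Lambda_2^+=-\int_0^\infty e^{tD_1}\Lambda_1^-(D_1X-XD_2)\Lambda_2^+e^{-tD_2}\,dt,
\]
and there is a similar formula for $\Lambda_1^+X\Lambda_2^-$.
\end{proof}

The second lemma is stated in the units of Section \ref{sec:error}, where $\eps\ell\ge a/2$. It does not use antisymmetry. Let $X$ act on functions of $q$ momenta in $(2\pi/\ell)\ZZ^3$ by changing $p_i$ into $p_i+k$, or $(p_i,p_l)$ into $(p_i+k,p_l-k)$. Assume that its matrix elements have norm at most $\ell^{-3}\varphi(k)$. We read $|k|^{-s}$ as $0$ at $k=0$.

\begin{lemma}\label{lem:kernel}
The following bounds hold.
\begin{enumerate}
\item[(a)] If $\varphi=|k|^{-2}$, then $\|X\Psi\|\le C\|\cM^{1/2}\Psi\|$.
\item[(b)] If $\varphi=|k|^{-1}$, then $|\langle\Phi,X\Psi\rangle|\le C\|\cM^{1/2}\Phi\|\|\cM^{1/2}\Psi\|$.
\item[(c)] If $\varphi=1$, then $|\langle\Phi,X\Psi\rangle|\le C\eps^{-1}\|\cM\Phi\|\|\cM\Psi\|$.
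\item[(d)] If $\varphi=|k|^{-2}$ and $\Psi\in\Ran\Pi$, then $\|\Pi^\perp X\Psi\|^2\le C\eps^{-1}\|\cM\Psi\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We fix the unchanged momenta and, in the two-body case, $p_i+p_l$. Only the variable $p=p_i$ remains. Let $[p]=|p|+\eps$. Since $\eps\ell\ge a/2$, comparison with integrals gives
\[
 \ell^{-3}\sum_{p\ne p'}|p-p'|^{-s}[p]^{-t}\le C[p']^{3-s-t}\quad(0<s,t<3<s+t),\qquad\ell^{-3}\sum_p[p]^{-4}\le\frac C\eps .
\]
By the first bound, Schur's test with the function $[p]^{-3/2}$ applies to the kernels $|p-p'|^{-2}[p]^{-1}$ and $[p']^{-1}|p-p'|^{-1}[p]^{-1}$. This proves (a) and (b). The second bound and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:L1}
 \ell^{-3/2}\sum_p|\hat\Psi(p)|\le C\eps^{-1/2}\Big(\sum_p[p]^4|\hat\Psi(p)|^2\Big)^{1/2},
\end{equation}
which proves (c).

For (d), let $\Psi_1=\one(\sum_iT_1(p_i)\le\delta/2)\Psi$. On the momentum support of $\Psi-\Psi_1$ we have $\cM\ge1/C$. So (a) gives $\|X(\Psi-\Psi_1)\|\le C\|\cM\Psi\|$. Since $T_1$ is $1$-Lipschitz, only transfers $|k|\ge\delta/4$ contribute to $\Pi^\perp X\Psi_1$. As $\ell^{-3}\sum_{|k|\ge\delta/4}|k|^{-4}\le C$, Young's inequality and \eqref{eq:L1} give $\|\Pi^\perp X\Psi_1\|\le C\eps^{-1/2}\|\cM\Psi\|$.
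\end{proof}

\end{document}
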